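\documentclass{llncs}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\newcommand{\Ot}{\tilde O}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Dynamic Monge Matrices and Exact Distances\\ in Grids and $k$-Outerplanar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We give a deterministic, online, fully dynamic exact distance oracle for directed $k$-outerplanar graphs with arbitrary non-negative real weights. For any fixed $\eps>0$, a weight change takes $\Ot(k^{1+\eps})$ amortized time and a distance query takes $\Ot(k)$ time. For the weighted $\sqrt n\times\sqrt n$ grid, and for every planar graph of outerplanarity $O(\sqrt n)$, this is $O(n^{1/2+\eps})$ per operation. The previous bound for these graphs was the $\Ot(n^{2/3})$ of Fakcharoenphol and Rao [FOCS'01]. The exponent $1/2$ is that of the conditional lower bound of Abboud and Dahlgaard [FOCS'16].

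\medskip

The main tool is a data structure for the Monge matrix of boundary distances obtained by gluing planar graphs along a path. With $b$ boundary vertices, it maintains this $b\times b$ matrix under weight increases and decreases in $\Ot(b^{1+\eps})$ amortized time, with polylogarithmic access to entries. Shortest paths may cross the glued path any number of times.
\end{abstract}

\section{Introduction}

We call a matrix $F$ \emph{Monge} if $F(i,j)+F(i',j')\le F(i,j')+F(i',j)$ whenever $i\le i'$ and $j\le j'$. The distances between the vertices on one face of a planar graph form two triangular Monge matrices, known together as a \emph{dense distance graph}. Fakcharoenphol and Rao~\cite{FR} showed how to run Dijkstra's algorithm on a union of dense distance graphs in time near-linear in the number of vertices. Their algorithm needs range queries in the matrices. Kaplan, Mozes, Nussbaum and Sharir~\cite{KMNS} showed that submatrix queries in a $b\times b$ Monge matrix can be supported after reading only $\Ot(b)$ entries.\footnote{$\Ot(\cdot)$ suppresses polylogarithmic factors. Hidden constants may depend on $\eps$.} Gawrychowski, Mozes and Weimann reduced the space to linear~\cite{GMW}, and later made the query time optimal~\cite{GMW2}.

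A principal application of these data structures is the following problem: maintain a weighted planar graph under updates, so that the exact distance between two query vertices can be reported quickly. The bound of $\Ot(n^{2/3})$ per operation~\cite{FR} has been improved only by logarithmic factors~\cite{GK,KMNS,Klein}; see~\cite{KW} for a recent account. Searching the Monge matrices is no longer the bottleneck. The cost lies in the matrices themselves. Raising one weight can expose $\Theta(b^2)$ unrelated new entries, and the known oracles recompute all of them.

Das, Probst Gutenberg and Wulff-Nilsen~\cite{DGW} obtained $\Ot(\sqrt n)$ per operation when the updates are known in advance, and also when there are only insertions. They ask whether the gap between $n^{2/3}$ and $\sqrt n$ can be closed, and whether a dense distance graph can be maintained in sublinear time. In the other direction, Abboud and Dahlgaard~\cite{AD} showed that $O(k)$ operations on a weighted $O(k)\times O(k)$ grid compute the $(\min,+)$ product of a fixed $k\times k$ matrix with a vector given online. An exponent below $1/2$ on grids would therefore give truly subquadratic online matrix-vector multiplication.\footnote{The lower bound in~\cite{AD} is stated under the APSP hypothesis, since refuted~\cite{AV}, and under the OMv conjecture~\cite{HKNS}. We refer only to the reduction, and claim no unconditional optimality.}

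\paragraph{\bf Contribution.}
We reach the exponent $1/2+\eps$ online, with arbitrary weight increases and decreases, on grids and on all planar digraphs of outerplanarity $O(\sqrt n)$. More generally, the time per operation is $\Ot(k^{1+\eps})$ on $k$-outerplanar digraphs (Section~\ref{sec:oracle}). We do not improve the bound for \emph{all} planar graphs: for outerplanarity above $n^{2/3}$ the oracle of~\cite{FR} remains faster.

The oracle rests on a data structure that maintains a glued dense distance graph in time almost linear in its number of \emph{vertices}. We first show that the glued matrix is the lower envelope of the unglued matrix and an ordered family of functions $f(i)+g(j)$, however the shortest paths wind (Section~\ref{sec:seam}). We evaluate this envelope by a lazy recursion, which caches subproblems by their content (Section~\ref{sec:ds}). We then bound the number of cache misses by an argument that looks into the future, although the algorithm does not (Section~\ref{sec:count}).

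Several ingredients are borrowed. Eliminating separator vertices in order is nested dissection~\cite{LRT}. Persistent distance sequences that are spliced by binary search were used by Schmidt~\cite{Schmidt} for acyclic grids. Incremental computation by caching function calls is due to Pugh and Teitelbaum~\cite{PT}. The hierarchy of time intervals in our analysis is that of offline dynamic algorithms~\cite{DGW,Eppstein}. Amortizing over objects of which each arc supports only a few follows Demetrescu and Italiano~\cite{DI}.

\section{Preliminaries and Our Results}\label{sec:prelim}

Weights are non-negative reals, which we only add, subtract and compare. An \emph{update} sets the weight of one arc. A deleted arc gets a formal, very large weight, so updates include deletions and reinsertions.

A \emph{piece} is a strongly connected digraph drawn without crossings in a disc. Its vertices on the boundary of the disc are its \emph{terminals}, and each terminal must have exactly one neighbor. We use the following known result.

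\medskip
\noindent{\bf Dijkstra's algorithm on Monge matrices~\cite{FR,GMW,KMNS}.}
{\em Consider pieces with $b$ terminals in total, where some terminals are identified and $O(1)$ further arcs are added. Given access to the distances between the terminals of each piece, the distances from one source to all terminals of the union can be found with $\Ot(b)$ time and accesses.}
\medskip

\noindent This is the algorithm of~\cite{FR}, with its subrow minimum structures built as in~\cite[Lemma 3.1]{KMNS} or~\cite[Lemma 2]{GMW}.

A \emph{profile} is a sequence of reals indexed by an interval. We store its first value and its string of consecutive differences. The string is kept in a persistent balanced tree with partial sums. It is also kept, in both directions, in the deterministic structure of Mehlhorn, Sundar and Uhrig~\cite{MSU}, which supports non-destructive splits, concatenations and equality tests in polylogarithmic time. This gives the following.

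\begin{proposition}\label{prop:profile}
In $\Ot(1)$ time we can evaluate, restrict, reverse or concatenate profiles, add a constant to a profile, and test two profiles for equality. If the difference of two profiles is monotone, their pointwise minimum or maximum can be formed in $\Ot(1)$ time by binary search.
\end{proposition}

We call the last operation a \emph{splice}. The trees can also carry one flag per entry, so that setting all flags or finding a flagged entry takes $\Ot(1)$ time. The \emph{profiles of a piece} are, for each terminal, the distances to and from all terminals in cyclic order.

Let $H_0$ be a piece with terminals $1,\dots,b$ in cyclic order, and let $p<b/2$. For $t\le p$, let $H_t$ be obtained from $H_{t-1}$ by identifying the consecutive terminals $t$ and $b+1-t$. The resulting non-terminal vertex is the $t$-th \emph{stitch}. We say that $H_p$ is obtained from $H_0$ by \emph{zipping}. Our results are as follows; see also Table~\ref{table}.

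\begin{theorem}\label{thm:zip}
Fix $\eps>0$. Suppose that $H_0$ undergoes $T$ online updates, and that its profiles are provided initially and after each update. The profiles of $H_p$ can be maintained deterministically in total time $\Ot(b^{1+\eps}(b+T))$.
\end{theorem}

The algorithm never inspects $H_0$, and need not be told which arc changed. Within the same bound one can rebuild the structures of~\cite{GMW} after each update, and so support submatrix maximum queries in the distance matrix of $H_p$.

\begin{theorem}\label{thm:oracle}
Fix $\eps>0$. Given an $n$-vertex digraph with a $k$-outerplanar embedding, one can construct, in $\Ot(nk^{1+\eps})$ time and space, a deterministic data structure that supports updates in $\Ot(k^{1+\eps})$ amortized time and exact distance queries in $\Ot(k)$ time.
\end{theorem}

\begin{corollary}\label{cor:grid}
The $\sqrt n\times\sqrt n$ grid, with arbitrary weights in all four directions, has such an oracle with $O(n^{1+\eps})$ construction time and space, $O(n^{1/2+\eps})$ amortized update time, and $\Ot(\sqrt n)$ query time.
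\end{corollary}

\begin{table}[h]\small\centering
\begin{tabular}{|l|l|l|l|l|}\hline
graphs & updates & update time & query time & \\ \hline\hline
planar & online & $\Ot(n^{2/3})$ & $\Ot(n^{2/3})$ & \cite{FR,GK,KMNS,Klein}\\ \hline
planar & offline, or insertions only & $\Ot(\sqrt n)$ & $\Ot(\sqrt n)$ & \cite{DGW}\\ \hline
grid & online & $O(n^{1/2+\eps})$ & $\Ot(\sqrt n)$ & Corollary~\ref{cor:grid}\\ \hline\hline
$k$-outerplanar & online & $\Ot(k^2)$ & $\Ot(k)$ & recomputation with~\cite{FR}\\ \hline
$k$-outerplanar & online & $\Ot(k^{1+\eps})$ & $\Ot(k)$ & Theorem~\ref{thm:oracle}\\ \hline
\end{tabular}
\smallskip
\caption{Exact dynamic distance oracles with arbitrary non-negative weights.}\label{table}
\end{table}

\section{The Structure of Distances Across a Seam}\label{sec:seam}

\paragraph{\bf Blocks.}
A \emph{block} consists of stitches $t_0+1,\dots,t_1$ and target terminals $t_1+1,\dots,z$, where $z\le b-t_1$. Its \emph{size} is $w=\max(t_1-t_0,z-t_1)$. Its input has two parts:
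\begin{itemize}
\item for each target $u$, the profile of distances in $H_{t_0}$ from the terminals $u,\dots,b-t_1$ to $u$;
\item for each of its stitches $t$, the profiles of distances in $H_t$ between that stitch and the terminals, in both directions.
\end{itemize}
Its output is the first part with $H_{t_1}$ in place of $H_{t_0}$.

\begin{lemma}[the block data structure]\label{lem:block}
For any fixed $\eps>0$, the output of a block of size $w$ can be maintained over $T$ updates in total time $\Ot(b^{\eps}w(w+T))$.
\end{lemma}

\begin{proof}[of Theorem~\ref{thm:zip}, assuming Lemma~\ref{lem:block}]
We keep four copies of each block, obtained by reversing the arcs, the order of the terminals, or both. After each update we go through $t=1,\dots,p$. When we reach $t$, we know the distances in $H_{t-1}$ between each of $t$ and $b+1-t$ and the terminals $t+1,\dots,b-t$. By the Monge property, one splice for each direction gives the profiles of the $t$-th stitch in $H_t$.

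If $t<p$, let $\ell$ be the largest power of two dividing $t$. We run the block with stitches $(t-\ell,t]$ and targets $(t,\min(t+\ell,p)]$. Its input comes from $H_0$ if $t=\ell$. Otherwise it comes from the block run at step $t-\ell$, whose targets include the present ones. Its output provides what step $t+1$ needs. Finally, we run the block with all $p$ stitches and all remaining terminals as targets. The sizes of these blocks are at most $b$ and sum to $O(b\log b)$.
\qed\end{proof}

Until the end of Section~\ref{sec:count} we fix one block and prove Lemma~\ref{lem:block}. Let $\delta>0$ be a small constant and $r=\lceil b^{\delta^2}\rceil$. Let $m=r^\Delta$ be the least power of $r$ exceeding $w$, so $\Delta=O(1)$.

We use \emph{columns} $j=1,\dots,m$ and \emph{rows} $i=1,\dots,2^{L-1}$, where $L=\lceil\log_2 b\rceil+1$. Column $j$ stands for the target $z_j=\min(t_1+j,z)$. Row $i$ stands for the source $s_i=\max(b+1-t_1-i,\,t_1+1)$. The pair $(i,j)$ is \emph{valid} if $s_i\ge z_j$. The first row and the first column are valid, and validity is preserved when $i$ or $j$ decreases.

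For $0\le t\le m$ let $H^t=H_{\min(t_0+t,t_1)}$. Let $D_t(i,j)$ be the distance from $s_i$ to $z_j$ in $H^t$ if $(i,j)$ is valid, and $-\infty$ otherwise. We are given the columns of $D_0$, and we want those of $D_m$. If $H^t$ has a new stitch $x_t$, then
\begin{equation}\label{eq:elim}
D_t(i,j)=\min\{D_{t-1}(i,j),\ f_t(i)+g_t(j)\},
\end{equation}
where $f_t$ and $g_t$ are the given distances to and from $x_t$. Otherwise $D_t=D_{t-1}$.

\paragraph{\bf Uncrossing.}
We draw all paths in the disc of $H^m$. A simple path in $H^t$ between terminals of $H^m$ is then a path that avoids the later stitches. The \emph{tip} is the boundary arc between $s_1$ and $z_1$, where the seam ends. The \emph{near side} of a simple path from $s_i$ to $z_j$ is the set of faces on the same side as the tip. The other faces form its \emph{far side}.

\begin{lemma}\label{lem:uncross}
Given $(i,j,t)$ and $(i',j',t')$, write $i^+=\max(i,i')$ and $i^-=\min(i,i')$, and similarly for $j$ and $t$. If $(i^+,j^+)$ is valid, then
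\[D_{t^-}(i^+,j^+)+D_{t^+}(i^-,j^-)\le D_t(i,j)+D_{t'}(i',j').\]
If weights are positive and shortest paths are unique, then the near side of the shortest path for $(i,j,t)$ can only shrink when $i$ or $j$ decreases or $t$ increases.
\end{lemma}
\begin{proof}
We use the lattice of planar flows~\cite{KNK}. Let $U,U'$ be the near sides of the two shortest paths. Every arc on the boundary of $U$ has $U$ on the same side, say the left, and likewise for $U'$. The same is then true for $U\cup U'$ and $U\cap U'$. The boundaries of these two sets together use each arc as often as the two paths do.

The boundary of $U\cup U'$ is a unit flow from $s_{i^+}$ to $z_{j^+}$, and that of $U\cap U'$ is a unit flow from $s_{i^-}$ to $z_{j^-}$. Both lie in $H^{t^+}$. A path in $H^{t^-}$ does not meet the part of the seam between the tip and a later stitch. All faces around that stitch are thus in $U\cup U'$, so the first flow lies in $H^{t^-}$. The inequality follows.

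If $(i,j,t)=(i^+,j^+,t^-)$, then both flows have minimum cost. With positive weights and unique shortest paths, the first flow is the first path. Hence $U\cup U'=U$.
\qed\end{proof}

A function of $(i,j)$ is \emph{nondecreasing} if it is so in each variable. We write $A\preceq B$ if $B-A$ is non-negative and nondecreasing. When $D_t$ is involved, these notions refer to valid pairs only. By Lemma~\ref{lem:uncross}, each $D_t$ is Monge, and $D_t-D_s$ is nondecreasing for $s\le t$. In particular,
\begin{equation}\label{eq:down}
D_t(i,j)<D_s(i,j)\quad\Longrightarrow\quad D_t(i',j')<D_s(i',j')\ \text{ for all } i'\le i,\ j'\le j.
\end{equation}

\paragraph{\bf Ordered families.}
A \emph{box} is a product of intervals $[i_0,i_1]\times[j_0,j_1]$. A function is \emph{separable} if it has the form $f(i)+g(j)$, and we store it as the profiles of its first row and first column. The \emph{cross} of a function $F$ on a box is
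\[F^\times(i,j)=F(i,j_0)+F(i_0,j)-F(i_0,j_0).\]
This is the separable function that agrees with $F$ on the first row and column. If $F$ is Monge then $F\preceq F^\times$.

A sequence $Y_a,\dots,Y_c$ of separable functions on a box is an \emph{ordered family} if each $Y_t-Y_{t-1}$ is nondecreasing. We write $\Phi_t=\min(Y_a,\dots,Y_t)$. Given a row or a column, its profiles in all the $\Phi_t$ take $c-a$ splices to compute.

The functions $f_t+g_t$ need not be ordered, because paths can cross the seam repeatedly. We replace them by $X_t=D_t^\times$, with the cross taken on the box of all rows and columns.

\begin{lemma}\label{lem:X}
The family $X_0,\dots,X_m$ is ordered, $D_t\preceq X_t$, and $D_t=\min(D_{t-1},X_t)$. The family can be computed in $\Ot(m)$ time.
\end{lemma}
\begin{proof}
The first two claims follow from Lemma~\ref{lem:uncross}. If $D_t<D_{t-1}$ at $(i,j)$, then by~\eqref{eq:down} this also holds at $(i,1)$, $(1,j)$ and $(1,1)$. So $D_t=f_t+g_t$ at all four points, and $X_t(i,j)=D_t(i,j)$. This proves the third claim.

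The first column of $D_0$ is given, and we read its first row entry by entry. In the first row or column, the second term of~\eqref{eq:elim} is strictly smaller on a prefix. We find this prefix by binary search.
\qed\end{proof}

We will compare several weightings of the same graph. An ordered family $Y_a,\dots,Y_c$ is \emph{faithful} to a weighting $G$ if $D_t\preceq Y_t\preceq X_t$ on its box for all $t\in[a,c]$, where $D$ and $X$ are taken in $G$. By Lemma~\ref{lem:X}, a faithful family satisfies
\begin{equation}\label{eq:rep}
\min(D_a,\Phi_t)=D_t .
\end{equation}

\begin{lemma}\label{lem:cross}
(a) Let $Y_a,\dots,Y_c$ be ordered, and let $Z_t=\Phi_t^\times$. Then $Z_a,\dots,Z_c$ is ordered and $\Phi_t\preceq Z_t\preceq Y_t$. If $Y$ is faithful to $G$, then so is $Z$.

\noindent(b) On a box whose first row and column are valid, the crosses $D_t^\times$ form a faithful ordered family.
\end{lemma}
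\begin{proof}
(a) Let $i\le i'$ and $j\le j'$. Suppose $\Phi_t$ is attained by $Y_s$ at $(i,j')$ and by $Y_{s'}$ at $(i',j)$. Since $Y$ is ordered,
\[Y_{\max(s,s')}(i,j)+Y_{\min(s,s')}(i',j')\le Y_s(i,j')+Y_{s'}(i',j).\]
So $\Phi_t$ is Monge, and $\Phi_t\preceq Z_t$. The functions $Y_t-\Phi_t\ge0$ and $\Phi_t-\Phi_{t-1}=\min(0,Y_t-\Phi_{t-1})$ are nondecreasing. The separable functions $Y_t-Z_t$ and $Z_t-Z_{t-1}$ agree with them on the first row and column. Hence $Z_t\preceq Y_t$ and $Z$ is ordered.

If $Y$ is faithful, each $Y_s-D_a=(Y_s-D_s)+(D_s-D_a)$ is nondecreasing. By~\eqref{eq:rep}, so is $\Phi_t-D_t=\max(\Phi_t-D_a,0)$. Thus $D_t\preceq\Phi_t\preceq Z_t\preceq Y_t\preceq X_t$.

(b) We have $D_t\preceq D_t^\times$ since $D_t$ is Monge. The functions $X_t-D_t^\times$ and $D_t^\times-D_{t-1}^\times$ are separable. On the first row and column they agree with $X_t-D_t$ and $D_t-D_{t-1}$.
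\qed\end{proof}

\section{A Lazy Data Structure for a Block}\label{sec:ds}

\paragraph{\bf Positions and nodes.}
A \emph{position} is a pair $(K,J)$ of a range $K=(a,c]$ of stitch indices and a range $J=[j_0,j_1]$ of columns. The root position has $K=J=\{1,\dots,m\}$. The $r^2$ children of a position are obtained by splitting both ranges into $r$ equal parts. For siblings we write $\pi_1\lhd\pi_2$ if both ranges of $\pi_1$ lie strictly before those of $\pi_2$. An antichain of $\lhd$ has fewer than $2r$ elements. Hence a set of siblings with no chain longer than $\ell$ has fewer than $2r\ell$ elements.

A \emph{node} consists of a position $(K,J)$, a dyadic interval $I=[i_0,i_1]$ of rows, and an ordered family $Y_a,\dots,Y_c$ on $I\times J$. Two nodes are equal if these data are equal. The \emph{root node} consists of the root position, all rows, and the current family $X$. A node is \emph{trivial} if $|J|=1$ or $Y_c(i_1,j_1)=\Phi_c(i_1,j_1)$. In the second case $\Phi_c=Y_c$ on the whole box.

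The children of a nontrivial node depend only on its data. Let $Z_t=\Phi_t^\times$. Consider a child position, with $K'=(a',c']$ and $J'=[j_0',j_1']$. Let $\sigma$ be the first row $i\in I$ with
\begin{equation}\label{eq:start}
\min_{a'\le t\le c'}Z_t(i,j_1')\le\min_{c'<t\le c}Z_t(i,j_1'),
\end{equation}
where an empty minimum is $\infty$. Let $\tau$ be the last row $i\in I$ with
\begin{equation}\label{eq:end}
\min_{a'<t\le c'}Z_t(i,j_0')<\min_{a\le t\le a'}Z_t(i,j_0').
\end{equation}
The \emph{window} of the position is $[\sigma,\tau]$. It is empty if either row does not exist.

Partition $[\sigma,\infty)$ into the maximal dyadic intervals $I'$ with $|I'|\le \min I'-\sigma+1$, which we call the \emph{$\sigma$-intervals}. There are at most two of each length. Every $\sigma$-interval $I'$ that meets the window gives a child, whose family is $Z_{a'},\dots,Z_{c'}$ restricted to $I'\times J'$. Note that $I'\subseteq I\cap[\sigma,2\tau-\sigma]$, and that each child position has at most $2L$ children. By Lemma~\ref{lem:cross}, if a node is faithful to $G$ then so are its descendants.

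For a valid pair, let $t^*(i,j)$ be the least $t$ with $D_t(i,j)=D_m(i,j)$ under the current weights.

\begin{lemma}\label{lem:window}
Let $N$ be a nontrivial node.
\begin{enumerate}
\item[(a)] Suppose $N$ is faithful to the current weights, $(i,j)\in I\times J'$ is valid, and $t^*(i,j)\in K'$. Then $i$ is in the window of $(K',J')$.
\item[(b)] If $\pi_1\lhd\pi_2$ have nonempty windows, then $\tau_2<\sigma_1$.
\item[(c)] Suppose $\pi_1\lhd\dots\lhd\pi_\ell$ have nonempty windows, and a row $y$ satisfies $\sigma_1\le y\le2\tau_u-\sigma_u$ for all $u\ge2$. Then $\ell\le L+1$. In particular, any row lies in the boxes of $O(rL)$ children of $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) At $(i,j)$ we have $Z_{t^*}\le X_{t^*}=D_m$. For every $t$ we have $Z_t\ge D_t\ge D_m$, and the last inequality is strict if $t<t^*$. Since $Z$ is ordered, \eqref{eq:start} and~\eqref{eq:end} hold in row $i$.

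(b) At row $\sigma_1$ and the last column of $\pi_1$, some $Z_t$ with $t\le c_1\le a_2$ is at most all $Z_{t'}$ with $t'>c_1$. This persists in later rows and columns. So~\eqref{eq:end} fails for $\pi_2$ from row $\sigma_1$ on.

(c) By (b), $y-\sigma_u\ge2(y-\tau_u)>2(y-\sigma_{u-1})\ge0$ for all $u\ge2$.
\qed\end{proof}

\paragraph{\bf Estimates.}
Each position has a \emph{cache} that holds the last $M$ nodes inserted there, for a value $M=L^{O(1)}$ fixed in Section~\ref{sec:count}. The caches are kept from one update to the next. They determine, for every node $N$, an \emph{estimate} $B_N$ on its box, stored as one profile per column. Each entry of $B_N$ is flagged \emph{open} or \emph{closed}. There are three cases.

\begin{enumerate}
\item If $N$ is trivial, then $B_N=\Phi_c$, and all entries are closed.
\item If $N$ is nontrivial and not cached, then $B_N(i,j)$ is the maximum of
\begin{equation}\label{eq:sur}
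\begin{aligned}
&\Phi_c(i,j_0)+Y_a(i,j)-Y_a(i,j_0), &\qquad& \Phi_c(i,j_1)+Y_c(i,j)-Y_c(i,j_1),\\
&\Phi_c(i_0,j)+Y_a(i,j)-Y_a(i_0,j), && \Phi_c(i_1,j)+Y_c(i,j)-Y_c(i_1,j).
\end{aligned}
\end{equation}
Entries in rows $i_0$ and $i_1$ are closed, and the others are open.
\item If $N$ is cached, extend the estimate of each child to all rows of $I$. Before the child's first row, use the row-to-row differences of $Z_{a'}$. After its last row, use those of $Z_{c'}$. The added entries are closed. Then $B_N(i,j)$ is the minimum of the closed value $Z_a(i,j)$ and the extended estimates of the children that contain column $j$. It inherits the flag of the minimizer. Ties go first to $Z_a$, and then to the earlier range $K'$.
\end{enumerate}

\begin{lemma}\label{lem:est}
Every estimate has the following properties.
\begin{enumerate}
\item[(a)] $B_N-Y_a$ and $Y_c-B_N$ are nondecreasing in $i$.
\item[(b)] Closed entries are at least $\Phi_c$, and rows $i_0$ and $i_1$ are closed.
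\item[(c)] If $N$ is faithful to the current weights and $t^*(i,j)\in K$, then $B_N(i,j)\le D_m(i,j)$.
\end{enumerate}
Moreover, a column of $B_N$ takes $O(1)$ splices in case 2, given $\Phi_c$ on the sides of the box. It takes $O(rL)$ splices in case 3.
\end{lemma}
\begin{proof}
The functions $\Phi_c-Y_a$ and $Y_c-\Phi_c$ are nondecreasing. Under the hypothesis of (c), $\Phi_c\le X_{t^*}=D_m$ at $(i,j)$. This settles case 1.

In case 2, the same monotonicity shows that all terms of~\eqref{eq:sur} are at most $\Phi_c$, and equality is attained in rows $i_0$ and $i_1$. The row-to-row differences of the four terms are those of $Y_a$, $\Phi_c(\cdot,j_1)$, $\Phi_c(\cdot,j_0)$ and $Y_c$. At every row they are in this nondecreasing order, so splices apply and (a) holds.

In case 3 we use induction. The differences of an extended estimate lie between those of $Z_{a'}$ and $Z_{c'}$. Since $Z_a=Y_a$ and $Z_c\preceq Y_c$, this gives (a). It also orders the differences of children with distinct ranges $K'$. Of two children with the same position, the one with the earlier rows has the larger differences everywhere, by the extension rule. Hence the minimum can be formed by splices.

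In its first and last rows, a child's estimate is closed and at least $\min(Z_{a'},\dots,Z_{c'})$. The extension stays above this minimum, which is at least $\Phi_c$. A child that contains row $i_0$ or $i_1$ has it as its first or last row. This gives (b). Finally, (c) follows from Lemma~\ref{lem:window}(a).
\qed\end{proof}

\paragraph{\bf The algorithm.}
After an update we compute the root node and look it up in its cache. The \emph{tentative output} is $\min(D_0,B_{\rm root})$ on the valid pairs. Entries of $D_0$ are closed and win ties. Since $B_{\rm root}-D_0$ is nondecreasing in $i$, this takes one splice per column. If no entry is open, the tentative output equals $D_m$ by Lemma~\ref{lem:est}(b,c), and we stop.

Otherwise we take an open entry $(i,j)$ and follow the minimizers down from the root. This gives nodes $N_0,N_1,\dots,N_d$, where $N_d$ is not cached. All of them are nontrivial. All their boxes contain $(i,j)$, because extensions are closed. We call this event a \emph{miss} at depth $d$. We insert $N_d$ into the cache of its position, evict the oldest node there if the cache is full, restore the estimates, and repeat.

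A cached node stores its estimate, its children with their estimates from cases 1 and 2, and pointers to those children that are cached. To handle a miss, we build these for $N_d$. We then update the pointers of the at most $M$ nodes cached at the parent position. Finally, we recompute the columns of $N_d$ in all nodes cached at ancestor positions, bottom-up, and in the tentative output. No other entries change. By Proposition~\ref{prop:profile}, two nodes at depth $d$ can be compared in $\Ot(m/r^d)$ time. Thus
\begin{equation}\label{eq:cost}
\text{a miss at depth $d$ costs }\ \Ot(r^2M\cdot m/r^d),
\end{equation}
and the rest of an update costs $\Ot(Mm)$.

\section{The Number of Misses}\label{sec:count}

There are $r^{2d}$ positions at depth $d$. We show that the amortized number of misses at this depth is only about $r^d$. The plan is as follows. A miss occurs only where some stitch really shortens a path (Lemma~\ref{lem:miss}). Among the children of a node with this property, all but about $r$ consist of true distances, and so do not depend on how they were reached (Lemmas~\ref{lem:stray} and~\ref{lem:canon}). A single arc affects few such nodes (Lemma~\ref{lem:arc}).

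\paragraph{\bf What a miss implies.}
Fix a weighting $G$. Let $\pi=((a',c'],[j_0',j_1'])$ be a position whose parent has range $(a,c]$. Let $\theta_G(\pi)$ be the first row $i$ with $D_{c'}(i,j_1')=D_c(i,j_1')$, or $\infty$ if there is none. If $i<\theta_G(\pi)$, then by Lemma~\ref{lem:X} some $y\in(c',c]$ has $X_y<D_{c'}$ at $(i,j_1')$. So~\eqref{eq:start} fails in row $i$ for any faithful family. That is,
\begin{equation}\label{eq:theta}
\text{if $Z_{a'},\dots,Z_c$ is faithful to $G$, then }\ \sigma\ge\theta_G(\pi).
\end{equation}

\begin{lemma}\label{lem:miss}
Consider a miss $N_0,\dots,N_d$ at $(i,j)$. Let $G$ be a weighting that is at least the current one on every arc, and suppose $N_d$ is faithful to $G$. Then every $N_l$, with position $\pi_l=((a,c],[j_0,j_1])$, satisfies $D_c(i,j_0)<D_a(i,j_0)$ in $G$. Also $\theta_G(\pi_l)\le i$ for $l\ge1$.
\end{lemma}
\begin{proof}
Let $a,c,j_0,j_1,Y,\Phi$ refer to $N_d$. Let $D,X$ refer to $G$, and let $\hat D\le D$ denote the current distances. The open entry $S=B_{N_d}(i,j)$ of the tentative output satisfies $S\le \hat D_m(i,j)$.

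This inequality is strict if $t^*(i,j)\le a$. Indeed, if $t^*=0$ then $S$ beat the entry of $D_0$. If $0<t^*\le a$, take the last $N_l$ whose range contains $t^*$. By Lemmas~\ref{lem:window}(a) and~\ref{lem:est}(c), it has a child with estimate at most $\hat D_m(i,j)$ whose range precedes that of $N_{l+1}$. In both cases the competitor would have won a tie.

Suppose $D_c(i,j_0)=D_a(i,j_0)$. We have $\Phi_c\ge D_c$, and $Y_a-D_a$ is nondecreasing. The first term of~\eqref{eq:sur} therefore gives
\[S\ge D_a(i,j)\ge\hat D_a(i,j)\ge \hat D_m(i,j)\ge S.\]
So $t^*\le a$ and $S=\hat D_m(i,j)$, a contradiction.

Suppose next that $D_m(i,j_1)<D_c(i,j_1)$. Then some $y>c$ has $X_y(i,j_1)<\Phi_c(i,j_1)$. Since $X_y-Y_c$ is nondecreasing, the second term of~\eqref{eq:sur} gives $S>X_y(i,j)\ge\hat D_m(i,j)$, a contradiction.

Thus $D_c<D_a$ at $(i,j_0)$, and $D_c=D_m$ at $(i,j_1)$. By~\eqref{eq:down}, both facts pass to the ancestors' larger ranges.
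\qed\end{proof}

\paragraph{\bf Anchored children.}
Let $N$ be faithful to $G$, and let $N'$ be a child with rows $I'$. We use the notation of Section~\ref{sec:ds}, with distances taken in $G$. The child is \emph{live} if $D_{c'}(i,j_0')<D_{a'}(i,j_0')$ for some $i\in I'$. It is \emph{anchored} if
\begin{equation}\label{eq:anch}
\sigma>i_0,\qquad D_{a'}(i_0,j_1')<D_a(i_0,j_1'),\qquad D_{a'}(\max I',j_0)<D_a(\max I',j_0).
\end{equation}

\begin{lemma}\label{lem:stray}
Only $O(rL^2)$ children of $N$ are live and not anchored.
\end{lemma}
\begin{proof}
It suffices to show that they occupy $O(rL)$ positions. By~\eqref{eq:down}, a live child has $D_{c'}<D_a$ at $(i_0,j_0')$ and at $(\sigma,j_0)$.

The positions with $\sigma=i_0$ form an antichain, by Lemma~\ref{lem:window}(b).

Take two positions of live children, where $\pi_1$ has the earlier stitches and the later columns. Since $c_1\le a_2$, we have $D_{a_2}<D_a$ in row $i_0$ at the last column of $\pi_2$. So the positions that violate the second condition contain no such pair, and there are fewer than $2r$ of them.

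Finally, let $\pi_1\lhd\dots\lhd\pi_\ell$ have live children that violate the third condition. For $u\ge2$ we have $D_{a_u}\le D_{c_1}<D_a$ at $(\sigma_1,j_0)$. Hence the violating child at $\pi_u$ has $\sigma_1<\max I'\le2\tau_u-\sigma_u$. Lemma~\ref{lem:window}(c) with $y=\sigma_1$ gives $\ell\le L+1$.
\qed\end{proof}

For an anchored child, let $Q=[i_0,\max I']\times[j_0,j_1']$. By~\eqref{eq:down} and~\eqref{eq:anch}, $D_t<D_a$ on the first row and column of $Q$ for all $t\in[a',c]$. We call these values of $D_t$ the \emph{support} of the child. By~\eqref{eq:rep} they equal the values of $\Phi_t$. Hence $Z_t=D_t^\times$ on $Q$ for all $t\in[a',c]$.

This describes the child without reference to the family of $N$. We say that a node at position $(K',J')$ with rows $I'$ is \emph{canonical for $G$} if some dyadic interval $I\supseteq I'$, with first row $i_0$, has the following properties. Put $Z_t=D_t^\times$ on $Q$ for $t\in[a',c]$, and let $\sigma$ be the first row of $Q$ satisfying~\eqref{eq:start}. Then~\eqref{eq:anch} holds, $I'$ is a $\sigma$-interval, and the node's family is $Z_{a'},\dots,Z_{c'}$.

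Anchored children are canonical. A canonical node stays canonical if weights are increased without changing its support, since $D_a$ can only grow.

\begin{lemma}\label{lem:canon}
Each position $\pi$ has at most $2L^2$ canonical nodes for $G$. Each of them is faithful to $G$, and its first row is at least $\theta_G(\pi)$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:cross}(b) gives faithfulness, and then~\eqref{eq:theta} gives $\sigma\ge\theta_G(\pi)$. In row $i_0$ we have $Z_t=D_t$, and~\eqref{eq:start} fails there. So $i_0<\theta_G(\pi)\le\sigma$, and $I$ is one of the $L$ dyadic intervals that contain $\theta_G(\pi)$. The choice of $I$ determines the crosses and $\sigma$. This leaves at most $2L$ choices for $I'$.
\qed\end{proof}

\paragraph{\bf The influence of one arc.}
For a position $\pi=((a,c],[j_0,j_1])$, let $\Lambda_G(\pi)$ be the set of rows $i$ such that
\begin{itemize}
\item $D_c(i,j_0)<D_a(i,j_0)$, and
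\item $i\ge\theta_G(\pi')$ for every non-root position $\pi'$ that is $\pi$ or an ancestor of $\pi$.
\end{itemize}
By~\eqref{eq:down}, this set is an interval, and it is contained in that of the parent. If $\pi_1\lhd\pi_2$, then~\eqref{eq:down} shows that all rows of $\Lambda_G(\pi_2)$ are smaller than $\theta_G(\pi_1)$. So they precede all rows of $\Lambda_G(\pi_1)$.

For the analysis only, perturb $G$ by positive infinitesimals so that shortest paths are unique. Let $P(i,j,t)$ be the resulting path for $D_t(i,j)$. For an arc $e$, let $E_t(i,j)=\alpha_t(i)+\beta_t(j)$ be the length of the shortest walk in $H^t$ from $s_i$ to $z_j$ through $e$. Here $\beta_t(j)$ is the distance from the head of $e$ to $z_j$. The function $E_t$ is separable, at least $D_t$, and nonincreasing in $t$.

\begin{lemma}\label{lem:arc}
Fix $G$, $e$ and $d$. Call $(i,j,t)\in\Lambda_G(\pi)\times J\times K$ \emph{relevant} for $\pi=(K,J)$ if $D_t(i,j)<D_a(i,j)$. All but $O((2r)^d)$ positions at depth $d$ have the following property. If $P(i,j,t)$ uses $e$ for some relevant triple, then $D_t(i,j)=E_t(i,j)$ for all relevant triples.
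\end{lemma}
\begin{proof}
Let $\chi(i,j,t)\in\{0,1,2\}$ be the number of faces of $e$ on the far side of $P(i,j,t)$. The path uses $e$ exactly when $\chi=1$. By Lemma~\ref{lem:uncross}, $\chi$ is nonincreasing in $i$ and $j$, and nondecreasing in $t$. Write $\Lambda=\Lambda_G(\pi)$. Call $\pi$ \emph{exceptional} if, for some $\xi\in\{1,2\}$,
\[\chi(1,j_0,c)\ge\xi>\chi(1,j_1,a)\qquad\text{or}\qquad \chi(\min\Lambda,1,c)\ge\xi>\chi(\max\Lambda,1,a).\]

Fix $\xi$. By monotonicity, no position of the first kind has both earlier stitches and later columns than another one of the same depth. So there are fewer than $2r^d$ of them. The parent of a position of the second kind is also of the second kind. Two siblings $\pi_1\lhd\pi_2$ cannot both be of this kind, since $\max\Lambda_2<\min\Lambda_1$ and $a_2\ge c_1$. So there are at most $(2r)^d$ of them.

Now let $\pi$ be non-exceptional. Then $\chi(i,1,t)$ has a constant value $\varphi$ on $\Lambda\times[a,c]$, and $\chi(1,j,t)$ has a constant value $\gamma$ on $J\times[a,c]$. Suppose a relevant path $P(i,j,t)$ uses $e$. By monotonicity, $\varphi,\gamma\ge1$.

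Let $x_u$ be the stitch of largest index on this path. Then $u\in K$, and the path is $P(i,j,u)$. One face at $x_u$ is on the near side of every path in $H^u$, and another is on the far side of $P(i,j,u)$. By Lemma~\ref{lem:uncross}, $P(i,1,u)$ and $P(1,j,u)$ also pass through $x_u$. By uniqueness, the first shares its prefix up to $x_u$ with $P(i,j,u)$, and the second shares its suffix. One of them uses $e$, so $\varphi=1$ or $\gamma=1$.

Assume $\varphi=1$; the other case is symmetric. Take any $i\in\Lambda$, $j\in J$ and $t\in K$. Then $D_t(i,1)=\alpha_t(i)+\beta_t(1)$. Since $\gamma\ge1$, the head of $e$ is on $P(1,j,t)$ or on its far side. A shortest path in $H^t$ from there to $z_1$ must meet $P(1,j,t)$. Exchanging suffixes gives $D_t(1,1)+\beta_t(j)\le D_t(1,j)+\beta_t(1)$. Hence
\[X_t(i,j)=D_t(i,1)+D_t(1,j)-D_t(1,1)\ge E_t(i,j).\]
At a relevant triple, Lemma~\ref{lem:X} gives $D_t=X_s$ for some $s\in(a,t]$. Therefore $D_t=X_s\ge E_s\ge E_t\ge D_t$.
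\qed\end{proof}

\paragraph{\bf Periods and records.}
Let $q=\lceil b^\delta\rceil$, and let $h$ be the least integer with $q^h\ge m$. Then $h\le\lceil1/\delta\rceil+1$. For $0\le\lambda\le h$, split the times $0,\dots,T$ into consecutive \emph{periods of level $\lambda$}, of length $q^{h-\lambda}$. The weighting of a period gives each arc its maximum weight during that period.

At a given time, let $G_0\ge G_1\ge\dots\ge G_h$ be the weightings of the periods containing it. Here $G_h$ is the current weighting. An arc is \emph{new} in a period of level $\lambda\ge1$ if its weights in $G_\lambda$ and $G_{\lambda-1}$ differ. Such an arc is updated during the enclosing period of level $\lambda-1$. So the periods of one level have $O(q(T+m))$ new arcs in total.

Given a miss $N_0,\dots,N_d$, we assign levels $h=\lambda_0\ge\lambda_1\ge\dots\ge\lambda_d$ so that $N_l$ is faithful to $G_{\lambda_l}$.
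\begin{itemize}
\item If $N_{l+1}$ is not anchored in $G_{\lambda_l}$, let $\lambda_{l+1}=\lambda_l$.
\item Otherwise, let $\lambda_{l+1}$ be the least $\lambda$ for which its support is the same in $G_\lambda$ as in $G_{\lambda_l}$. Then $N_{l+1}$ is canonical for $G_{\lambda_{l+1}}$.
\end{itemize}
In both cases, by~\eqref{eq:theta} and Lemma~\ref{lem:canon},
\begin{equation}\label{eq:first}
\text{the first row of $N_l$ is at least }\ \theta_{G_{\lambda_l}}(\pi_l)\qquad(l\ge1).
\end{equation}
The \emph{record} of $N_l$ is the pair formed by $N_l$ and the current period of level $\lambda_l$.

\begin{lemma}\label{lem:records}
For some $\kappa=O(rL^2)$, the number of distinct records at depth $d$, over all misses, is $O(q\,r^{h+1}(T+m)\,\kappa^d)$.
\end{lemma}
\begin{proof}
Take $\kappa=CrL^2$ for a large constant $C$. Let $R(l,\lambda)$ be the number of records of depth $l$ and level $\lambda$. There are at most $T+1$ records of depth $0$. Consider the record of $N_{l+1}$ in a miss at $(i,j)$. Let $\lambda=\lambda_{l+1}$, and let $i_0$ be the first row of $N_l$. The node $N_d$ is faithful to $G_\lambda$, so Lemma~\ref{lem:miss} applies with $G=G_\lambda$. There are four cases.

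\smallskip\noindent\emph{Case 1: $N_{l+1}$ is not anchored.}
It is live by Lemma~\ref{lem:miss}, and its period is that of $N_l$. By Lemma~\ref{lem:stray} there are at most $\kappa R(l,\lambda)$ such records.

\smallskip\noindent\emph{Case 2: it is anchored and $\lambda=0$.}
There are $O(1+T/m)$ periods of level $0$, and $r^{2(l+1)}\le mr^{l+1}$ positions. By Lemma~\ref{lem:canon} there are $O((T+m)\kappa^{l+1})$ such records.

\smallskip\noindent\emph{Case 3: it is anchored, $\lambda\ge1$, and $i_0\ge\theta_{G_\lambda}(\pi_{l'})$ for all $1\le l'\le l$.}
By~\eqref{eq:anch} in $G_\lambda$, all rows of $Q$ lie in $\Lambda_{G_\lambda}(\pi_l)$. So every triple of the support is relevant for $\pi_l$. By the minimality of $\lambda$, some value of the support is smaller in $G_\lambda$ than in $G_{\lambda-1}$. Its path in $G_\lambda$ therefore uses a new arc $e$.

If $\pi_l$ had the property of Lemma~\ref{lem:arc} for $G_\lambda$ and $e$, the family of $N_{l+1}$ would be $E_{a'},\dots,E_{c'}$. Its last member is the smallest, so $N_{l+1}$ would be trivial, which it is not. Thus each period and new arc allow $O((2r)^l)$ choices of $\pi_l$. Each choice allows at most $r^2\cdot2L^2$ canonical nodes. This gives $O(qr(T+m)\kappa^{l+1})$ records.

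\smallskip\noindent\emph{Case 4: it is anchored, $\lambda\ge1$, and $i_0<\theta:=\theta_{G_\lambda}(\pi_{l'})$ for some $1\le l'\le l$.}
The first row of $N_{l'}$ is at most $i_0$. By~\eqref{eq:first} we have $\lambda_{l'}\ne\lambda$, and hence $\lambda_{l'}>\lambda$. By Lemma~\ref{lem:miss} we have $i_0<\theta\le i$, so the boxes of $N_{l'},\dots,N_l$ all contain row $\theta$.

This row is determined by $\lambda$ and the record of $N_{l'}$. Given these, Lemma~\ref{lem:window}(c) leaves at most $\kappa^{l-l'}$ choices for $N_l$. Each has at most $2r^2L\le r\kappa$ children.

\smallskip
Put $\nu(l,\lambda)=R(l,\lambda)/\kappa^l$. The four cases give
\[\nu(l+1,\lambda)\le\nu(l,\lambda)+O(qr(T+m))+r\sum_{l'\le l}\ \sum_{\lambda'>\lambda}\nu(l',\lambda').\]
The depth $\Delta$ and the number of levels are constants. Downward induction on $\lambda$ therefore gives $\nu(l,\lambda)=O(q\,r^{h+1-\lambda}(T+m))$.
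\qed\end{proof}

\begin{proof}[of Lemma~\ref{lem:block}]
Fix a position and a period, and consider a record with both. In a miss that produces it, go up from its node to the nearest anchored node, or to the root if there is none. That node has the same period. It is either canonical for the period's weighting or the root node of that weighting. It determines our node once the row intervals on the way down are specified. So there are at most $M_0=(\Delta+1)\cdot2L^2\cdot(2L)^\Delta$ such records. We set $M=2(h+1)M_0$.

Split the insertions at one position into runs of $M$. The nodes inserted in one run are distinct, because each stays cached during the next $M-1$ insertions. Suppose a full run starts at time $T_0$ and ends at time $T_1$. At most $(h+1)M_0=M/2$ of its records have a period that contains $T_0$. The periods of the others begin in $(T_0,T_1]$, and these intervals are disjoint for different runs. Hence the number of insertions at the position is at most $M$ plus twice its number of records. In particular, the algorithm terminates.

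By Lemma~\ref{lem:records}, there are $O(Mr^{2d}+q\,r^{h+1}(T+m)\kappa^d)$ misses at depth $d$. By~\eqref{eq:cost}, the total time is
\[\Ot\big(q\,r^{h+3}L^{O(\Delta)}\,m(T+m)\big).\]
We have $m\le rw$, $q=O(b^\delta)$, and $r^{h+5}=O(b^{\delta+7\delta^2})$. Taking $\delta$ small enough in terms of $\eps$ completes the proof.
\qed\end{proof}

\section{Dynamic Distance Oracles}\label{sec:oracle}

It remains to build the input graph by zipping. We use one more operation, a \emph{join}, which identifies one terminal of a piece with one terminal of a disjoint piece and makes it a non-terminal. Every path between the two pieces passes through this vertex. So each profile of the joined piece is a concatenation of $O(1)$ parts of old profiles, with constants added. A join of pieces with $b$ terminals thus takes $\Ot(b)$ time.

\paragraph{\bf A decomposition into discs.}
We treat connected components separately, and add missing reverse arcs as deleted arcs. In the vertex-face incidence graph of a $k$-outerplanar embedding, every face is within distance $2k$ of the outer face. Take a breadth-first tree of this incidence graph. Replace each vertex by a path of zero-weight edges, with its parent face along one side and its edges attached in order along the other.

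The resulting graph has $O(n)$ vertices, maximum degree three, and the same distances. Its dual has a spanning tree $\mathcal T^*$ of depth $O(k)$, rooted at the outer face. The edges whose duals are not in $\mathcal T^*$ form a spanning tree $\mathcal T$. Split $\mathcal T$ recursively by removing one edge at a time, so that the depth is $O(\log n)$ and every resulting \emph{cluster} has $O(1)$ tree edges leaving it~\cite{Fred}. Finally, give every edge a midpoint, and put the weight of each arc on its first half.

\begin{lemma}\label{lem:decomp}
Every cluster $C\neq\mathcal T$ has a piece $H(C)$ that consists of the vertices of $C$ and their half-edges, and has $O(\min(k,|C|))$ terminals. If $C$ splits into $C_1$ and $C_2$, then $H(C)$ is obtained from $H(C_1)$ and $H(C_2)$ by one join and at most two zippings.
\end{lemma}
\begin{proof}
Let $\Gamma(C)$ consist of the duals of the tree edges leaving $C$, together with the paths in $\mathcal T^*$ from their endpoints to the root. This is a connected dual subgraph with $O(k)$ edges. It contains the fundamental cycles of those dual edges, so it crosses every edge that leaves $C$. It crosses no tree edge inside $C$.

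Cut the sphere along $\Gamma(C)$, splitting the midpoint of each crossed edge in two. Since $\Gamma(C)$ is connected, the parts are discs. Let $H(C)$ be the part that contains $C$. Its terminals are copies of midpoints, each with one neighbor.

Let $e$ be the tree edge between $C_1$ and $C_2$. The fundamental cycle of its dual separates $C_1$ from $C_2$. Once a root path of $\Gamma(C_2)$ touches this cycle, it follows a root path from a face of $e$, which belongs to $\Gamma(C_1)$. So $\Gamma(C_2)$ makes no further cuts in $H(C_1)$, and vice versa.

The graph $\Gamma(C_1)\cup\Gamma(C_2)$ consists of $\Gamma(C)$, the dual of $e$, and initial parts of the two root paths from the faces of $e$. Restoring $e$ is a join. The two paths now dangle, and we remove them one after the other, each from its free end. The two terminals of a pendant dual edge are consecutive on the disc, so removing each path is a zipping.
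\qed\end{proof}

\paragraph{\bf The oracle.}
\begin{proof}[of Theorem~\ref{thm:oracle}]
We maintain the profiles of all pieces $H(C)$, using Theorem~\ref{thm:zip} for each zipping. An update changes one half-edge, and we process the $O(\log n)$ pieces containing it bottom-up. The numbers of terminals of all pieces sum to $O(n\log n)$. So the construction and $T$ updates take $\Ot((n+T)k^{1+\eps})$ time. We rebuild everything after every $n$ updates. This bounds the space and keeps the cost of profile operations polylogarithmic in $n$.

For a query $(u,v)$, take the clusters $\{u\}$ and $\{v\}$, and the maximal clusters that contain neither vertex. These $O(\log n)$ clusters partition the vertices. Identifying the two copies of each split midpoint turns their pieces into the whole graph. They have $O(k\log n)$ terminals, and their profiles give access to each distance in $\Ot(1)$ time. We add the arcs out of $u$ and into $v$, and run Dijkstra's algorithm on Monge matrices in $\Ot(k)$ time.
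\qed\end{proof}

\begin{proof}[of Corollary~\ref{cor:grid}]
Use as clusters the rectangles obtained by halving the grid in alternating directions. The terminals of a rectangle are the midpoints of the edges leaving it. Two halves are merged by one join and at most one zipping. A rectangle with $s$ vertices has $O(\sqrt s)$ terminals. By Theorem~\ref{thm:zip}, the construction and $T$ updates take $\Ot(n^{1+\eps/2}+Tn^{1/2+\eps/2})$ time. We rebuild after every $\sqrt n$ updates, and answer queries as above.
\qed\end{proof}

Outerplanarity is used only in Lemma~\ref{lem:decomp}. A general planar graph, such as a long cylinder, needs pieces with terminals on several faces. A path between two such faces can pass the seam on either side, and Lemma~\ref{lem:uncross} then fails. Extending Theorem~\ref{thm:zip} to a constant number of faces is the remaining step toward $n^{1/2+\eps}$ time on all planar graphs, and we leave it open.

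\begin{thebibliography}{99}
\bibitem{AD} A. Abboud and S. Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. In \emph{FOCS}, 2016. arXiv:1605.03797.
\bibitem{AV} J. Alman and V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem{DGW} D. Das, M. Probst Gutenberg, and C. Wulff-Nilsen. A near-optimal offline algorithm for dynamic all-pairs shortest paths in planar digraphs. In \emph{SODA}, 2022. arXiv:2606.01809.
\bibitem{DI} C. Demetrescu and G. F. Italiano. A new approach to dynamic all pairs shortest paths. \emph{J. ACM}, 51(6), 2004.
\bibitem{Eppstein} D. Eppstein. Offline algorithms for dynamic minimum spanning tree problems. \emph{J. Algorithms}, 17(2), 1994.
\bibitem{FR} J. Fakcharoenphol and S. Rao. Planar graphs, negative weight edges, shortest paths, and near linear time. \emph{J. Comput. Syst. Sci.}, 72(5), 2006. Preliminary version in FOCS 2001.
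\bibitem{Fred} G. N. Frederickson. Ambivalent data structures for dynamic 2-edge-connectivity and $k$ smallest spanning trees. \emph{SIAM J. Comput.}, 26(2), 1997.
\bibitem{GK} P. Gawrychowski and A. Karczmarz. Improved bounds for shortest paths in dense distance graphs. In \emph{ICALP}, 2018. arXiv:1602.07013.
\bibitem{GMW} P. Gawrychowski, S. Mozes, and O. Weimann. Improved submatrix maximum queries in Monge matrices. In \emph{ICALP}, 2014. arXiv:1307.2313.
\bibitem{GMW2} P. Gawrychowski, S. Mozes, and O. Weimann. Submatrix maximum queries in Monge matrices are equivalent to predecessor search. In \emph{ICALP}, 2015. arXiv:1502.07663.
\bibitem{HKNS} M. Henzinger, S. Krinninger, D. Nanongkai, and T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. In \emph{STOC}, 2015.
\bibitem{KMNS} H. Kaplan, S. Mozes, Y. Nussbaum, and M. Sharir. Submatrix maximum queries in Monge matrices and Monge partial matrices, and their applications. In \emph{SODA}, 2012.
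\bibitem{KW} A. Karczmarz and M. W{\l}odarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.
\bibitem{KNK} S. Khuller, J. Naor, and P. Klein. The lattice structure of flow in planar graphs. \emph{SIAM J. Discrete Math.}, 6(3), 1993.
\bibitem{Klein} P. N. Klein. Multiple-source shortest paths in planar graphs. In \emph{SODA}, 2005.
\bibitem{LRT} R. J. Lipton, D. J. Rose, and R. E. Tarjan. Generalized nested dissection. \emph{SIAM J. Numer. Anal.}, 16(2), 1979.
\bibitem{MSU} K. Mehlhorn, R. Sundar, and C. Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. \emph{Algorithmica}, 17(2), 1997.
\bibitem{PT} W. Pugh and T. Teitelbaum. Incremental computation via function caching. In \emph{POPL}, 1989.
\bibitem{Schmidt} J. P. Schmidt. All highest scoring paths in weighted grid graphs and their application to finding all approximate repeats in strings. \emph{SIAM J. Comput.}, 27(4), 1998.
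\end{thebibliography}

\end{document}
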